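\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\bs}[1]{{\boldsymbol #1}}
\newcommand{\bu}{\bs u}\newcommand{\tu}{\tilde{\bs u}}
\newcommand{\bv}{\bs v}\newcommand{\bw}{\bs w}
\newcommand{\bg}{\bs g}\newcommand{\bz}{\bs z}
\newcommand{\by}{\bs y}\newcommand{\bd}{\bs d}
\newcommand{\br}{\bs r}\newcommand{\bff}{\bs f}
\newcommand{\bB}{\bs B}\newcommand{\bU}{\bs U}
\newcommand{\bV}{\bs V}\newcommand{\bW}{\bs W}
\newcommand{\bX}{\bs X}\newcommand{\bY}{\bs Y}
\newcommand{\bZ}{\bs Z}\newcommand{\bphi}{\bs\varphi}
\newcommand{\dlt}{{\delta\!t}}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}\newcommand{\cD}{\mathcal D}
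\newcommand{\cT}{\mathcal T}\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\title{Convergence of the incremental projection method\\ to suitable weak solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the incremental projection scheme for the incompressible Navier--Stokes equations, with conforming spaces and finite energy data. We give a compatibility condition which is necessary and sufficient for its convergence, and we show that the limits satisfy the strong energy inequality. We then prove that the limits satisfy the local energy inequality of Scheffer and Caffarelli--Kohn--Nirenberg. This is done for the semi-discrete scheme on any bounded Lipschitz domain, and for Taylor--Hood elements of any degree, either on locally quasi-uniform meshes with any time step, or on general regular meshes with $h^4=o(\dlt)$. No global inf-sup condition is used. The same conclusion is obtained on the torus for Fourier approximations with spherical truncation, including the classical Fourier--Galerkin method.
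\end{abstract}

\section{Introduction}

We consider the incompressible Navier--Stokes equations with unit density and viscosity,
\begin{subequations}\label{pb}
\begin{align}
\label{qdm}&\partial_t\bu+(\bu\cdot\nabla)\bu-\Delta\bu+\nabla p=\bff\quad\text{in }(0,T)\times\Omega,\\
&\dive\bu=0\ \text{ in }(0,T)\times\Omega,\qquad \bu=0\ \text{ on }(0,T)\times\partial\Omega,\qquad \bu(0)=\bu_0,
\end{align}
\end{subequations}
where
\begin{equation}\label{hyp:omega}
T>0,\quad \Omega\subset\R^d\text{ is a bounded connected Lipschitz open set},\quad d\in\{2,3\},
\end{equation}
and where the data always satisfy
\begin{equation}\label{hyp:data}
\bff\in L^2(0,T;H^{-1}(\Omega)^d),\qquad \bu_0\in L^2(\Omega)^d .
\end{equation}

Projection schemes go back to Chorin \cite{Chorin} and Temam \cite{Temam}. They replace the saddle point problem of each time step by a convection--diffusion problem followed by a Poisson problem. In the incremental version \cite{Goda}, the first of these problems contains the previous pressure. The error analysis for smooth solutions is reviewed in \cite{GMS}. Convergence without regularity assumptions is proved in \cite{KS} for finite differences and in \cite{GHLM} for the Marker-And-Cell scheme.

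Our starting point is the paper of Eymard and Maltese \cite{EM} on conforming approximations. They show that a subsequence of the approximate velocities converges in $L^2$ to a weak solution. They assume that a dense set of divergence-free fields has interpolates which are discretely divergence free, converge in $H^1$ and stay bounded in $L^\infty$. Weber \cite{Weber1} dispenses with this interpolator for finite elements and obtains the energy inequality from the initial time; she treats a second order scheme in \cite{Weber2}. The last section of \cite{EM} asks whether the limit is \emph{suitable}, that is, whether it satisfies the local energy inequality on which the partial regularity theory \cite{CKN} rests.

Suitability is known for some schemes which couple the velocity and the pressure. Guermond \cite{Gue06,Gue07} proved it for finite elements in continuous time, and Berselli, Fagioli and Spirito \cite{BFS} for a fully discrete scheme on the torus; see also \cite{FM}. The proofs in \cite{Gue06,Gue07,BFS} use a global estimate of the pressure, and hence an inf-sup condition, global inverse inequalities and elliptic regularity. They also use a discrete commutator property, which Fourier spaces do not have. The suitability of Fourier--Galerkin limits is stated as an open problem in \cite{BCI,BFS}, and partial results are given in \cite{BCI}.

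We prove the following results.
\begin{itemize}
\item If the pressure spaces are asymptotically dense, the scheme converges for all data \emph{if and only if} the compatibility condition \eqref{hyp:C} holds. This condition is weaker than that of \cite{EM}. The limits then satisfy the energy inequality from almost every time (Theorem \ref{thm:conv}).
\item The limits are suitable under a localization assumption on the spaces, which always holds for the semi-discrete scheme (Theorem \ref{thm:suit}).
\item This assumption holds for Taylor--Hood elements of any degree on any Lipschitz polyhedron, if the meshes are locally quasi-uniform inside $\Omega$ or if $h^4=o(\dlt)$. For an arbitrary pair of Lagrange elements, $h^2=o(\dlt)$ is enough (Theorem \ref{thm:fe}).
\item On the torus, the limits of Fourier approximations with spherical truncation are suitable, for any time step and also in continuous time (Theorem \ref{thm:fourier}).
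\end{itemize}
There are three main ingredients. First, testing the scheme with the time primitive of the velocity shows that the part of the discrete energy carried by the pressure vanishes in the limit. Second, the usual multiplier $\phi\bu$ is replaced by $S\bu$, where $S$ is a symmetric operator which preserves divergence-free fields, so that no further pressure estimate is needed. Third, in the Fourier case, the dissipation in a shell of frequencies varies slowly with its radius, and therefore cannot accumulate in the last shell. The cases which we cannot treat are listed in Section \ref{sec:open}.

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and the norm of $L^2(\Omega)$, $\langle\cdot,\cdot\rangle$ for the duality between $H^{-1}$ and $H^1_0$, and $L^q(E)$ for $L^q(0,T;E)$. The letter $C$ denotes constants which do not depend on the discretization parameter $N$. We let $\bV$ be the orthogonal complement of $\nabla H^1(\Omega)$ in $L^2(\Omega)^d$, $P_{\bV}$ the orthogonal projection on $\bV$, and $\bV^1=\bV\cap H^1_0(\Omega)^d$. The divergence-free elements of $C_c^\infty(\Omega)^d$ are dense in $\bV$ and in $\bV^1$. On $H_0^1(\Omega)^d$ we set
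\[
a(\bv,\bw)=(\nabla\bv,\nabla\bw),\qquad
b(\bu,\bv,\bw)=\frac12\int_\Omega\big((\bu\cdot\nabla)\bv\cdot\bw-(\bu\cdot\nabla)\bw\cdot\bv\big)=\int_\Omega \bB(\bu,\bv)\cdot\bw,
\]
where $\bB(\bu,\bv)=(\bu\cdot\nabla)\bv+\frac12(\dive\bu)\bv$. For any smooth function $\phi$, we have
\begin{equation}\label{eq:b}
|b(\bu,\bv,\bw)|\le C\|\bu\|_{L^3}\|\bv\|_{H^1}\|\bw\|_{H^1},\qquad
b(\bu,\bv,\phi\bv)=-\frac12\int_\Omega|\bv|^2\,\bu\cdot\nabla\phi .
\end{equation}

\begin{definition}[Weak solution]
A weak solution of \eqref{pb} is a weakly continuous function $\bu:[0,T]\to\bV$, with $\bu\in L^2(\bV^1)$, such that
\begin{equation}\label{eq:weak}
(\bu(t),\bphi)+\int_0^t\big(a(\bu,\bphi)+b(\bu,\bu,\bphi)-\langle\bff,\bphi\rangle\big)=(\bu_0,\bphi)\quad\text{for all }t\in[0,T],\ \bphi\in\bV^1 .
\end{equation}
It satisfies the strong energy inequality if, for $s=0$ and for almost every $s\in(0,T)$,
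\begin{equation}\label{eq:sei}
\frac12\|\bu(t)\|^2+\int_s^t\|\nabla\bu\|^2\le\frac12\|\bu(s)\|^2+\int_s^t\langle\bff,\bu\rangle\quad\text{for all }t\in[s,T].
\end{equation}
\end{definition}

It is classical that \eqref{eq:weak} is equivalent to the space-time formulation used in \cite{EM}. Note that $\bu(0)=P_{\bV}\bu_0$. Under \eqref{hyp:omega}--\eqref{hyp:data}, the pressure is a priori only a distribution in time. Following Wolf \cite{Wolf}, we therefore allow it to contain the time derivative of a harmonic function.

\begin{definition}[Suitable weak solution]\label{def:suit}
Let $\bu$ be a weak solution and let $\mathcal O\subset(0,T)\times\Omega$ be an open cylinder. A local pressure on $\mathcal O$ is a pair $(p,\eta)\in L^1_{\rm loc}(\mathcal O)\times L^\infty_{\rm loc}(\mathcal O)$, with $\eta$ harmonic in $x$, such that \eqref{qdm} holds in the sense of distributions on $\mathcal O$ with the pressure $p+\partial_t\eta$. We say that $\bu$ is suitable if, for every such $\mathcal O$ and $(p,\eta)$, the field $\bw=\bu+\nabla\eta$ satisfies
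\begin{multline}\label{eq:lei}
\iint|\nabla\bw|^2\Phi\le\iint\Big[\frac{|\bw|^2}2(\partial_t\Phi+\Delta\Phi)+\Big(\frac{|\bu|^2}{2}\bu+p\bw\Big)\cdot\nabla\Phi-\Phi\,(\bu\cdot\nabla)\bu\cdot\nabla\eta\Big]\\+\int_0^T\langle\bff,\Phi\bw\rangle\dt
\end{multline}
for all nonnegative $\Phi\in C_c^\infty(\mathcal O)$.
\end{definition}

A local pressure on $(0,T)\times\Omega$ always exists (Lemma \ref{lem:defect}). Whenever $\bu$ has a locally integrable pressure, we may take $\eta=0$, and \eqref{eq:lei} is exactly the inequality of \cite{CKN}. This is the case on the torus, and in $\Omega$ when $\bff\in L^2(L^2)$ (Remark \ref{rem:pressure}).

\section{The conforming projection scheme}\label{sec:scheme}

\subsection{Discretizations in space and time}

For $N\ge1$, we set $\dlt=T/N$ and $t^n=n\,\dlt$, and we assume that
\begin{equation}\label{hyp:spaces}
\bX_N\subset H^1_0(\Omega)^d\ \text{ and }\ M_N\subset H^1(\Omega)\cap L^2_0(\Omega)\ \text{ are closed subspaces},
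\end{equation}
where $L^2_0(\Omega)$ consists of the functions with zero mean. We denote by $Q_N$ the orthogonal projection of $L^2(\Omega)^d$ on $\nabla M_N$, and we set $P_N=I-Q_N$. The range of $P_N$ is the space of discretely divergence-free fields.

\subsection{The scheme}

The scheme is that of \cite{EM}. It starts from $\bu^0=P_N\bu_0$, $\tu^0=0$ and $p^0=0$. For $0\le n<N$, the \emph{prediction step} defines $\tu^{n+1}\in\bX_N$ by
\begin{equation}\label{eq:pred}
\frac1\dlt(\tu^{n+1}-\bu^n,\bw)+b(\tu^n,\tu^{n+1},\bw)+a(\tu^{n+1},\bw)+(\nabla p^n,\bw)=\frac1\dlt\int_{t^n}^{t^{n+1}}\langle\bff,\bw\rangle\dt
\end{equation}
for all $\bw\in\bX_N$. The \emph{correction step} defines $p^{n+1}\in M_N$ and $\bu^{n+1}$ by
\begin{equation}\label{eq:corr}
\dlt\,\nabla(p^{n+1}-p^n)=Q_N\tu^{n+1},\qquad \bu^{n+1}=P_N\tu^{n+1}.
\end{equation}
The Lax--Milgram theorem gives existence and uniqueness. We set
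\[
\bg^n=\dlt\,\nabla p^n,\qquad\bz^n=\bu^n+\bg^n .
\]
The two terms of $\bz^n$ are orthogonal, and
\begin{equation}\label{eq:z}
\bg^{n+1}=\bg^n+Q_N\tu^{n+1},\qquad\bz^{n+1}=\tu^{n+1}+\bg^n,\qquad\bz^{n+1}-\bz^n=\tu^{n+1}-\bu^n .
\end{equation}
We denote by $\bu_N,\bg_N,\bz_N,\tu_N^-,\tu_N$ the functions respectively equal to $\bu^n,\bg^n,\bz^n,\tu^n,\tu^{n+1}$ on $[t^n,t^{n+1})$. The first three are also defined at $t=T$, with $n=N$. With the notation
\[
\cL_N(\bw)=a(\tu_N,\bw)+b(\tu_N^-,\tu_N,\bw)-\langle\bff,\bw\rangle,
\]
the prediction step reads
\begin{equation}\label{eq:scheme}
(\bz^{n+1}-\bz^n+\bg^n,\bw)+\int_{t^n}^{t^{n+1}}\cL_N(\bw)\dt=0\quad\text{for all }\bw\in\bX_N .
\end{equation}

\section{A necessary and sufficient condition for convergence}\label{sec:conv}

\subsection{Assumptions on the spaces}

We keep the approximation assumption of \cite{EM} on the pressure spaces:
\begin{equation}\label{hyp:M}
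\text{every $q\in H^1(\Omega)\cap L^2_0(\Omega)$ is the limit in $H^1(\Omega)$ of a sequence $q_N\in M_N$.}
\end{equation}
Our compatibility condition is the following:
\begin{equation}\label{hyp:C}
\begin{array}{c}
\text{for every $\bphi\in\bV^1$, there exist $\bphi_N\in\bX_N$ such that}\\[.5ex]
\|\nabla(\bphi_N-\bphi)\|+\dlt^{-1}\|Q_N\bphi_N\|\to0 .
\end{array}
\end{equation}
The infimum of this quantity over $\bphi_N$ is a $1$-Lipschitz function of $\bphi$, so it suffices to check \eqref{hyp:C} on a dense subset of $\bV^1$. In particular the assumptions of \cite{EM} imply \eqref{hyp:C}, with $Q_N\bphi_N=0$.

\subsection{Energy estimate and compactness}

The first lemma is the estimate of \cite{EM}, written in our variables.

\begin{lemma}
Under Assumptions \eqref{hyp:omega}, \eqref{hyp:data}, \eqref{hyp:spaces}, we have for $0\le n\le l\le N$
\begin{equation}\label{eq:energy}
\frac12\|\bz^l\|^2+\frac12\sum_{j=n}^{l-1}\|\bz^{j+1}-\bz^j\|^2+\int_{t^n}^{t^l}\|\nabla\tu_N\|^2=\frac12\|\bz^n\|^2+\int_{t^n}^{t^l}\langle\bff,\tu_N\rangle,
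\end{equation}
and
\begin{equation}\label{eq:est}
\max_n\big(\|\bu^n\|+\|\bg^n\|+\|\tu^n\|\big)+\sum_{n=1}^N\Big(\|Q_N\tu^n\|^2+\|\tu^n-\tu^{n-1}\|^2+\dlt\|\nabla\tu^n\|^2\Big)\le C .
\end{equation}
Moreover $\tu_N-\bu_N$ and $\tu_N-\tu_N^-$ tend to $0$ in $L^2(L^2)$, and $\cL_N$ is bounded in $L^{4/3}(H^{-1})$.
\end{lemma}

\begin{proof}
Take $\bw=\tu^{n+1}=\bz^{n+1}-\bg^n$ in \eqref{eq:scheme}. Since $(\bg^n,\bu^n)=0$, the first term equals $(\bz^{n+1}-\bz^n,\bz^{n+1})$, which gives \eqref{eq:energy}. Young's inequality bounds the left-hand side of \eqref{eq:energy} for $n=0$. By \eqref{eq:z}, we have $Q_N\tu^{n+1}=Q_N(\bz^{n+1}-\bz^n)$ and, for $n\ge1$, $\tu^{n+1}-\tu^n=\bz^{n+1}-\bz^n-Q_N\tu^n$. This yields \eqref{eq:est} and the two limits. Finally $\tu_N^-$ is bounded in $L^4(L^3)$ by interpolation, and \eqref{eq:b} gives the bound on $\cL_N$.
\end{proof}

\begin{lemma}\label{lem:compact}
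Under Assumptions \eqref{hyp:omega}, \eqref{hyp:data}, \eqref{hyp:spaces}, \eqref{hyp:M}, \eqref{hyp:C}, every subsequence has a further subsequence along which, for some weak solution $\bu$,
\begin{itemize}
\item $\bu_N(t)\to\bu(t)$ weakly in $L^2$ for every $t\in[0,T]$, and $\tu_N\to\bu$ weakly in $L^2(H^1_0)$;
\item $\bu_N$, $\tu_N$ and $\tu_N^-$ converge to $\bu$ in $L^2(L^2)$.
\end{itemize}
Moreover, if $\bw_N$ is bounded in $L^\infty(H^1_0)$ and converges to $\bw$ in $L^2(L^2)$, then
\begin{equation}\label{eq:convb}
\int_0^Tb(\tu_N^-,\tu_N,\bw_N)\dt\to\int_0^Tb(\bu,\bu,\bw)\dt .
\end{equation}
\end{lemma}

\begin{proof}
Let $\bphi\in\bV^1$ and let $\bphi_N$ be given by \eqref{hyp:C}. By \eqref{eq:scheme},
\begin{equation}\label{eq:tested}
(\bz^l-\bz^n,\bphi_N)=-\int_{t^n}^{t^l}\Big(\cL_N(\bphi_N)+\frac1\dlt(\bg_N,Q_N\bphi_N)\Big)\dt .
\end{equation}
The last term of the integrand tends to $0$ uniformly, and the right-hand side is bounded by $C|t^l-t^n|^{1/4}$. Also $(\bz^n,\bphi_N)-(\bu^n,\bphi)\to0$ uniformly in $n$. By Ascoli's theorem, a subsequence of $(\bu_N,\bphi)$ converges uniformly to a continuous function. For $q$ and $q_N$ as in \eqref{hyp:M}, $(\bu_N,\nabla q)=(\bu_N,\nabla(q-q_N))$ tends uniformly to $0$. Since $\bV^1+\nabla H^1(\Omega)$ is dense in $L^2(\Omega)^d$, a diagonal extraction provides a weakly continuous $\bu:[0,T]\to\bV$ such that $\bu_N(t)\to\bu(t)$ weakly for all $t$.

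It follows that $\bu_N$, and hence $\tu_N$, converges to $\bu$ in $L^2(H^{-1})$. As $\tu_N$ is bounded in $L^2(H^1_0)$, it converges weakly in that space, and strongly in $L^2(L^2)$ by interpolation. The same holds for $\tu_N^-$, which therefore converges in $L^2(L^3)$.

By \eqref{eq:b}, we may now replace the first argument of $b$ on both sides of \eqref{eq:convb} by a fixed bounded function close to $\bu$ in $L^2(L^3)$. Each term of $b$ is then the product of a weakly and a strongly convergent sequence of $L^2(L^2)$, which proves \eqref{eq:convb}. Passing to the limit in \eqref{eq:tested} with $n=0$ gives \eqref{eq:weak}, because $(\bz^0,\bphi_N)=(\bu_0,P_N\bphi_N)\to(\bu_0,\bphi)$.
\end{proof}

We call such a function $\bu$ a \emph{limit of the scheme}. Limits as $N\to\infty$ are then taken along the corresponding subsequence.

\subsection{Pressure estimate}

The discrete energy $\|\bz^n\|^2=\|\bu^n\|^2+\dlt^2\|\nabla p^n\|^2$ contains a pressure term, which \eqref{eq:est} only shows to be bounded. To obtain any energy inequality from a positive time, we need this term to vanish.

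\begin{lemma}\label{lem:pressure}
Under the assumptions of Lemma \ref{lem:compact}, let $\bu$ be a limit of the scheme. Then $\bg_N\to0$ in $L^2(L^2)$, and $\int_0^t\tu_N\to\int_0^t\bu$ strongly in $H^1_0(\Omega)^d$ for every $t\in[0,T]$.
\end{lemma}

\begin{proof}
Let $\bU(t)=\int_0^t\bu$ and $\bU^n=\int_0^{t^n}\tu_N\in\bX_N$, and let $\bU_N=\bU^n$ on $[t^n,t^{n+1})$. Then $\bU_N$ is bounded in $L^\infty(H^1_0)$ and converges to $\bU$ in $L^2$, uniformly in time. By \eqref{eq:z}, we have $Q_N\bU^n=\dlt\,\bg^n$.

Fix $t$, and let $l$ satisfy $t^l\le t<t^{l+1}$. We take $\bw=\bU^n$ in \eqref{eq:scheme} and sum over $n<l$. We have $(\bg^n,\bU^n)=\dlt\|\bg^n\|^2$ and, by \eqref{eq:z} and \eqref{eq:est},
\begin{align*}
\sum_{n<l}\dlt\,a(\tu^{n+1},\bU^n)&=\frac12\|\nabla\bU^l\|^2+O(\dlt),\\
\sum_{n<l}(\bz^{n+1}-\bz^n,\bU^n)&=(\bz^l,\bU^l)-\dlt\sum_{n<l}\big(\|\tu^{n+1}\|^2+(\bg^n,Q_N\tu^{n+1})\big)\\
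&=(\bu^l,\bU^l)-\int_0^{t^l}\|\tu_N\|^2+O(\sqrt\dlt).
\end{align*}
Using Lemma \ref{lem:compact}, we obtain
\[
\lim_{N\to\infty}\Big(\int_0^{t^l}\|\bg_N\|^2+\frac12\|\nabla\bU^l\|^2\Big)=\int_0^t\big(\|\bu\|^2+\langle\bff,\bU\rangle-b(\bu,\bu,\bU)\big)-(\bu(t),\bU(t)).
\]
Since $\bU\in H^1(0,T;\bV^1)$, it is an admissible test function for the weak solution $\bu$. This shows that the right-hand side equals $\frac12\|\nabla\bU(t)\|^2$. On the other hand $\bU^l\to\bU(t)$ weakly in $H^1_0$. By lower semicontinuity, $\int_0^{t^l}\|\bg_N\|^2\to0$ and $\|\nabla\bU^l\|\to\|\nabla\bU(t)\|$. We conclude by noting that $\bU^l-\int_0^t\tu_N$ is $O(\sqrt\dlt)$ in $H^1_0$.
\end{proof}

\subsection{Convergence of the scheme}

\begin{theorem}\label{thm:conv}
Under Assumptions \eqref{hyp:omega}, \eqref{hyp:spaces}, \eqref{hyp:M}, the following statements are equivalent.
\begin{enumerate}
\item[(i)] Condition \eqref{hyp:C} holds.
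\item[(ii)] For all data \eqref{hyp:data}, every weak cluster point of $(\tu_N)$ in $L^2(L^2)$ is a weak solution.
\item[(iii)] For all data \eqref{hyp:data}, every subsequence has a further subsequence along which $\bg_N\to0$, $\bu_N\to\bu$ and $\tu_N\to\bu$ in $L^2(L^2)$, where $\bu$ is a weak solution satisfying the strong energy inequality.
\end{enumerate}
If the limit in (iii) satisfies the energy equality, as it does when $d=2$, then $\tu_N\to\bu$ in $L^2(H^1_0)$.
\end{theorem}

\begin{proof}
Assume (i). In view of Lemmas \ref{lem:compact} and \ref{lem:pressure}, only \eqref{eq:sei} has to be proved in (iii). After a further extraction, $\bz_N(s)\to\bu(s)$ in $L^2$ for almost every $s$. For $s=0$, Assumption \eqref{hyp:M} gives $P_N(\bu_0-P_{\bV}\bu_0)\to0$, so that $\limsup\|\bz^0\|\le\|\bu(0)\|$. For all these $s$, \eqref{eq:sei} follows from \eqref{eq:energy} by weak lower semicontinuity. If the energy equality holds, the same argument gives $\limsup\int_0^T\|\nabla\tu_N\|^2\le\int_0^T\|\nabla\bu\|^2$, which proves the last assertion.

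Clearly (iii) implies (ii). Assume (ii), and let $\bphi\in C_c^\infty(\Omega)^d$ be divergence free. Take $\bu_0=0$, and choose $\bff$ so that $\bu^*(t)=t\bphi$ solves \eqref{pb} with $p=0$. Write \eqref{eq:energy} with $n=0$ and $t^l\le t<t^{l+1}$, and integrate against a nonnegative function of $t$. This shows that any weak cluster point satisfies the inequality in \eqref{eq:sei} for $s=0$ and almost every $t$. A weak solution with this property coincides with the smooth solution $\bu^*$, by weak--strong uniqueness \cite{Serrin}. So the whole sequence $\tu_N$ converges weakly to $\bu^*$ in $L^2(H^1_0)$. Integrating against the function $1$, we get
\begin{multline*}
\limsup_{N\to\infty}\int_0^T\Big(\frac12\|\bu_N\|^2+\frac12\|\bg_N\|^2+(T-t)\|\nabla\tu_N\|^2\Big)\dt\\
\le\int_0^T(T-t)\langle\bff,\bu^*\rangle\dt=\int_0^T\Big(\frac12\|\bu^*\|^2+(T-t)\|\nabla\bu^*\|^2\Big)\dt .
\end{multline*}
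Hence $\bg_N\to0$ in $L^2(L^2)$ and $\tu_N\to\bu^*$ in $L^2(0,T/2;H^1_0)$. With $\bU^n$ as above, set $\bphi_N=48T^{-3}\dlt\sum_{n\le N/2}\bU^n$. Then $\bphi_N\to\bphi$ in $H^1_0$, and $\dlt^{-1}\|Q_N\bphi_N\|\le C\int_0^T\|\bg_N\|\to0$. This proves (i).
\end{proof}

\section{The local energy inequality}\label{sec:suit}

In this section $d=3$. (For $d=2$, weak solutions belong to $L^4(L^4)$ and \eqref{eq:lei} is an equality.)

\subsection{A formulation without pressure}

Let $\chi\in C_c^\infty(\Omega)$ and $\phi=\chi^2$. With $(1-\Delta)^{-1}$ taken on $\R^3$, we define
\[
Gw=\chi\,(1-\Delta)^{-1}(\chi w),\qquad S=\curl G\curl-\nabla G\dive,\qquad\sigma=-G\Delta .
\]
Localizing the vorticity in order to remove the pressure is a known device; see \cite{CLM}.

\begin{lemma}\label{lem:S}
The functions $S\bv$ and $\sigma q$ are supported in $\supp\chi$, and depend only on the values of $\bv$ and $q$ near $\supp\chi$. The operator $S$ is symmetric and nonnegative on $L^2(\Omega)^3$, it preserves divergence-free fields, and $S\nabla q=\nabla\sigma q$. The operators $L=S-\phi$ and $\sigma-\phi$ are bounded from $H^{j-1}$ to $H^j$ for $j=1,2$.
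\end{lemma}

\begin{proof}
Only the last assertion is not immediate. The operator $G$ and its commutators with derivatives gain two derivatives. As $\curl\curl-\nabla\dive=-\Delta$, the operator $S+G\Delta$ gains one. So does $-G\Delta-\phi=\chi(1-\Delta)^{-1}([\Delta,\chi]-\chi)$.
\end{proof}

The next lemma uses the pressure decomposition of \cite{Wolf} and the mollification argument of Duchon and Robert \cite{DR}.

\begin{lemma}\label{lem:defect}
Every weak solution $\bu$ has a local pressure on $(0,T)\times\Omega$. The difference $\cD(\Phi)$ between the right and left-hand sides of \eqref{eq:lei} is well defined, and does not depend on the local pressure. For $\psi\in C_c^\infty(0,T)$,
\begin{equation}\label{eq:defect}
\cD(\psi\chi^2)=\int_0^T\Big[\frac{\psi'}2(S\bu,\bu)-\psi\big(a(\bu,S\bu)+b(\bu,\bu,S\bu)-\langle\bff,S\bu\rangle\big)\Big]\dt .
\end{equation}
\end{lemma}

\begin{proof}
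Let $\bB=(\bu\cdot\nabla)\bu$. Write $\bff=\dive\mathbb F$ with $\mathbb F\in L^2(L^2)$, and extend $\bu$ and $\mathbb F$ by zero. By the Calder\'on--Zygmund theorem, $p_0=(-\Delta)^{-1}\dive\dive(\bu\otimes\bu-\mathbb F)$ belongs to $L^{3/2}(L^{3/2})$. The field
\[
\bu(t)-\bu(0)+\int_0^t(\bB-\Delta\bu+\nabla p_0-\bff)
\]
is bounded in $W^{-1,3/2}(\Omega)$, is divergence free, and vanishes on divergence-free test functions. By de Rham's theorem it equals $-\nabla\eta(t)$, with $\eta(t)$ harmonic. If $\eta(t)$ is normalized at one point, then $\eta$ is locally bounded, and $(p_0,\eta)$ is a local pressure.

Now let $(p,\eta)$ be any local pressure. Taking the divergence of \eqref{qdm} shows that $p-p_0$ is harmonic in $x$, hence locally in $L^1(L^\infty)$. As $\bw=\bu+\nabla\eta$ is locally in $L^3(L^3)\cap L^\infty(L^2)$, all the terms of \eqref{eq:lei} make sense. Let the index $\epsilon$ denote a radial mollification in space. Then
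\begin{equation}\label{eq:moll}
\partial_t\bw_\epsilon+\bB_\epsilon-\Delta\bw_\epsilon+\nabla p_\epsilon=\bff_\epsilon .
\end{equation}
Multiply by $\Phi\bw_\epsilon$, integrate by parts and let $\epsilon\to0$. Every term converges to its counterpart in \eqref{eq:lei}, except $\Phi\bB_\epsilon\cdot\bu_\epsilon$. Hence
\begin{equation}\label{eq:DR}
\cD(\Phi)=\lim_{\epsilon\to0}\iint\Phi\,\bB_\epsilon\cdot\bu_\epsilon+\frac12\iint|\bu|^2\,\bu\cdot\nabla\Phi,
\end{equation}
which depends on $\bu$ only.

Finally, take a local pressure on $(0,T)\times\Omega$. Since $S\nabla\eta=0$, the field $S\bw_\epsilon=S\bu_\epsilon$ is divergence free with compact support, and $(S\bw_\epsilon,\bw_\epsilon)=(S\bu_\epsilon,\bu_\epsilon)$. Multiplying \eqref{eq:moll} by $\psi S\bw_\epsilon$ gives
\[
\int_0^T\psi\,(\bB_\epsilon,\phi\bu_\epsilon)\dt=\int_0^T\Big[\frac{\psi'}2(S\bu_\epsilon,\bu_\epsilon)-\psi\big(a(\bu_\epsilon,S\bu_\epsilon)+(\bB_\epsilon,L\bu_\epsilon)-(\bff_\epsilon,S\bu_\epsilon)\big)\Big]\dt .
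\]
We have $\bB_\epsilon\to\bB$ locally in $L^{4/3}(H^{-1})$ and, by Lemma \ref{lem:S}, $L\bu_\epsilon\to L\bu$ in $L^4(H^1_0)$. So we can pass to the limit on the right, and \eqref{eq:defect} follows from \eqref{eq:DR} and \eqref{eq:b}.
\end{proof}

\subsection{Passing to the limit}

Let $S_N:\bX_N\to\bX_N$ be linear and let $\psi\in C_c^\infty(0,T)$ be nonnegative. We set $\psi_N=\psi(t^n)$ on $[t^n,t^{n+1})$, $\br_N=(S_N-S)\tu_N$, and
\[
\mathcal I_N=\sum_{n=1}^{N-1}\psi(t^n)\,(\bz^{n+1}-\bz^n+\bg^n,S_N\tu^{n+1}).
\]

\begin{lemma}\label{lem:crit}
Under the assumptions of Lemma \ref{lem:compact}, a limit $\bu$ of the scheme satisfies $\cD(\psi\chi^2)\ge0$ as soon as
\begin{equation}\label{eq:crit}
\liminf_{N\to\infty}\mathcal I_N\ge-\frac12\int_0^T\psi'\,(S\bu,\bu)\dt\qquad\text{and}\qquad\int_0^T\psi_N\,\cL_N(\br_N)\dt\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Taking $\bw=\psi(t^n)S_N\tu^{n+1}$ in \eqref{eq:scheme} gives $\mathcal I_N+\int_0^T\psi_N\big(\cL_N(S\tu_N)+\cL_N(\br_N)\big)\dt=0$. By \eqref{eq:b},
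\begin{align*}
\cL_N(S\tu_N)={}&\int_\Omega\phi|\nabla\tu_N|^2+\int_\Omega(\nabla\phi\cdot\nabla)\tu_N\cdot\tu_N-\frac12\int_\Omega|\tu_N|^2\,\tu_N^-\cdot\nabla\phi\\
&+a(\tu_N,L\tu_N)+b(\tu_N^-,\tu_N,L\tu_N)-\langle\bff,S\tu_N\rangle .
\end{align*}
After integration against $\psi_N$, the first term is weakly lower semicontinuous and all the others converge. Indeed $\tu_N$ and $\tu_N^-$ are bounded in $L^{10/3}(L^{10/3})$ and so converge in $L^3(L^3)$, while $L\tu_N$ converges in $L^2(H^1_0)$ and is bounded in $L^\infty(H^1_0)$, so that \eqref{eq:convb} applies. The conclusion follows from \eqref{eq:defect}.
\end{proof}

\subsection{Suitability of the limits}

For $\bv\in\bX_N$, let $|\bv|_N=\|Q_N\bv\|+\sqrt\dlt\,\|\nabla\bv\|$. We say that $\chi$ is \emph{admissible} if, for $N$ large, there exist linear maps $S_N:\bX_N\to\bX_N$, symmetric bilinear forms $\fs_N$ on $\bX_N$ and numbers $\varepsilon_N\to0$ such that, for all $\bv,\bw\in\bX_N$,
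\begin{subequations}\label{hyp:L}
\begin{align}
\label{L1}&\|S_N\bv-S\bv\|\le\varepsilon_N\|\bv\|,\qquad\|\nabla(S_N\bv-S\bv)\|\le C\|\bv\|,\\
\label{L2}&\|Q_N(S_N\bv-SQ_N\bv)\|\le C\sqrt\dlt\,|\bv|_N,\\
\label{L3}&|(\bw,S_N\bv)-\fs_N(\bw,\bv)|\le\varepsilon_N\|\bw\|\,|\bv|_N .
\end{align}
\end{subequations}

\begin{theorem}\label{thm:suit}
Under Assumptions \eqref{hyp:omega}, \eqref{hyp:data}, \eqref{hyp:spaces}, \eqref{hyp:M}, \eqref{hyp:C}, suppose that each point of $\Omega$ has a neighbourhood $\omega$ such that every $\chi\in C_c^\infty(\omega)$ is admissible. Then every limit of the scheme is suitable. This holds in particular for the semi-discrete scheme $\bX_N=H^1_0(\Omega)^3$, $M_N=H^1(\Omega)\cap L^2_0(\Omega)$.
\end{theorem}

\begin{proof}
In the semi-discrete case $Q_NSP_N=0$, and \eqref{hyp:L} holds with $S_N=S$ and $\fs_N(\bw,\bv)=(\bw,S\bv)$.

In general, it suffices to prove \eqref{eq:crit} for admissible $\chi$. Indeed, the convolutions of the distribution $\cD$ with space-time mollifiers of the form $\psi\chi^2$ are then nonnegative on any given compact set, when the supports are small enough. Hence $\cD\ge0$.

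\emph{Step 1: the time derivative and the pressure.} Write $[\bv]=(S\bv,\bv)\ge0$, $\by^n=Q_N\tu^n$ and $\bd^n=\tu^{n+1}-\tu^n$. Denote by $o^n$ any quantity such that $\sum_n|o^n|\to0$ as $N\to\infty$. By \eqref{eq:est}, the sums over $n$ of $\|\bd^n\|^2$, $|\bd^n|_N^2$ and $|\tu^n|_N^2$ are bounded. By Lemma \ref{lem:pressure}, $\dlt\sum_n\|\by^n+\bg^n\|^2\to0$. For $n\ge1$ we have $\bz^{n+1}-\bz^n=\bd^n+\by^n$. Hence \eqref{L2}, \eqref{L3} and the Cauchy--Schwarz inequality give
\[
I^n:=(\bz^{n+1}-\bz^n+\bg^n,S_N\tu^{n+1})=\fs_N(\bd^n,\tu^{n+1})+(\by^n+\bg^n,S\by^{n+1})+o^n .
\]
By symmetry,
\begin{align*}
2\fs_N(\bd^n,\tu^{n+1})&=\fs_N(\tu^{n+1},\tu^{n+1})-\fs_N(\tu^n,\tu^n)+\fs_N(\bd^n,\bd^n),\\
2(\bg^n,S\by^{n+1})&=[\bg^{n+1}]-[\bg^n]-[\by^{n+1}],\\
2(\by^n,S\by^{n+1})&=[\by^n]+[\by^{n+1}]-[Q_N\bd^n].
\end{align*}
Assumptions \eqref{hyp:L} also imply, for $\bv\in\bX_N$,
\begin{equation}\label{eq:sclose}
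|\fs_N(\bv,\bv)-[\bv]|\le\varepsilon_N\|\bv\|(\|\bv\|+|\bv|_N),\qquad\|Q_NSP_N\bv\|\le\varepsilon_N\|\bv\|+C\sqrt\dlt\,|\bv|_N .
\end{equation}
Therefore $\fs_N(\bd^n,\bd^n)=[P_N\bd^n]+[Q_N\bd^n]+o^n$. With $e^n=\fs_N(\tu^n,\tu^n)+[\bg^n]$, we arrive at
\[
2I^n=e^{n+1}-e^n+[P_N\bd^n]+[\by^n]+o^n\ge e^{n+1}-e^n+o^n .
\]
Summation by parts gives $2\mathcal I_N\ge-\int_0^T\psi'e_N\dt+o(1)$, where $e_N=e^{n+1}$ on $[t^n,t^{n+1})$. By \eqref{eq:sclose} and Lemmas \ref{lem:compact} and \ref{lem:pressure}, $e_N\to[\bu]$ in $L^1(0,T)$. This proves the first part of \eqref{eq:crit}.

\emph{Step 2: the remainder.} By \eqref{L1}, $\psi_N\br_N$ is bounded in $L^\infty(H^1_0)$ and tends to $0$ in $L^2(L^2)$, hence weakly in $L^2(H^1_0)$. So the source term in $\int\psi_N\cL_N(\br_N)$ tends to $0$, and so does the convection term, by \eqref{eq:convb}.

For the diffusion term, fix a finite partition of $(0,T)$ into intervals, and let $\mathcal A$ be the operator of averaging in time over each of them. It commutes with $S_N-S$, so that
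\[
\int_0^Ta(\tu_N,\psi_N\br_N)\dt=\int_0^Ta(\mathcal A\tu_N,\psi_N\br_N)\dt+\int_0^Ta\big(\tu_N,(S_N-S)(I-\mathcal A)(\psi_N\tu_N)\big)\dt .
\]
By Lemma \ref{lem:pressure}, $\mathcal A\tu_N$ converges strongly in $L^2(H^1_0)$, and the first integral on the right tends to $0$. By \eqref{L1}, the upper limit of the modulus of the second is at most $C\|(I-\mathcal A)(\psi\bu)\|_{L^2(L^2)}$. This is arbitrarily small for a fine partition.
\end{proof}

\section{Taylor--Hood and other Lagrange finite elements}\label{sec:fe}

\subsection{Meshes and discrete spaces}

Let $\Omega$ be a Lipschitz polygon or polyhedron, and let $\cT=\cT_N$ be conforming simplicial meshes whose size $h_N$ tends to $0$. We assume that they are regular: the ratio of the diameter $h_K$ of an element $K$ to its inradius is uniformly bounded. We write $\|\cdot\|_E$ for the norm of $L^2(E)$, and $\omega_K$ for the union of the elements which touch $K$. Let $\mathbb P^r(\cT)$ be the space of continuous piecewise polynomials of degree at most $r$. For fixed $r,m\ge1$, we take
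\begin{equation}\label{eq:fe}
\bX_N=\mathbb P^r(\cT)^d\cap H^1_0(\Omega)^d,\qquad M_N=\mathbb P^m(\cT)\cap L^2_0(\Omega).
\end{equation}
Then \eqref{hyp:M} holds. The Taylor--Hood elements correspond to $r=m+1$.

Whenever $S$ or $\sigma$ appears, $d=3$ and we fix concentric balls with $\supp\chi\subset D_1\Subset D_2\Subset D_3\Subset\Omega$. We denote by $h$ and $\underline h$ the largest and the smallest diameter of the elements which meet $D_3$. The integer $N$ is always large.

\subsection{Local projections}

We call \emph{local projection} a linear projection $J$ of $L^2(\Omega)$ onto $\mathbb P^r(\cT)$, or of $L^2(\Omega)^d$ onto $\mathbb P^r(\cT)^d$, such that $\|Jw\|_K\le C\|w\|_{\tilde\omega_K}$ for all $K$. Here $\tilde\omega_K$ consists of a fixed number of layers of elements around $K$. The averaging quasi-interpolator of \cite{EG}, which we denote by $I^r$, is an example. The next lemma is a variant of the discrete commutator property \cite{Ber}.

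\begin{lemma}\label{lem:comm}
A local projection $J$ is uniformly bounded in $L^2$ and in $H^1$. For $j=1,2$ and $\bv\in\mathbb P^r(\cT)^3$,
\begin{equation}\label{eq:comm}
\|(I-J)S\bv\|+h\|\nabla(I-J)S\bv\|\le Ch^j\|\bv\|_{H^{j-1}(D_1)} .
\end{equation}
The same estimate holds in the scalar case, with $\sigma$ in place of $S$.
\end{lemma}

\begin{proof}
Let $\nu_K(w)=\|w-Jw\|_K+h_K\|\nabla(w-Jw)\|_K$. The inverse inequality on $K$ gives $\nu_K(w)\le C(\|w\|_{\tilde\omega_K}+h_K\|\nabla w\|_K)$, and $\nu_K(w)$ is unchanged when a finite element function is added to $w$. The Bramble--Hilbert lemma then yields
\begin{equation}\label{eq:BH}
\nu_K(w)\le Ch_K^j|w|_{H^j(\tilde\omega_K)},\qquad1\le j\le r+1 .
\end{equation}
This implies the stability in $H^1$. Let $\bar\phi$ and $\bar\bv$ be the mean values on $\tilde\omega_K$. We have
\begin{align*}
\nu_K(\phi\bv)&=\nu_K((\phi-\bar\phi)\bv)\le Ch_K\|\bv\|_{\tilde\omega_K},\\
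\nu_K(\phi\bv)&\le\nu_K(\phi(\bv-\bar\bv))+\nu_K(\phi\bar\bv)\le Ch_K^2\|\bv\|_{H^1(\tilde\omega_K)} .
\end{align*}
We write $S\bv=\phi\bv+L\bv$, apply \eqref{eq:BH} and Lemma \ref{lem:S} to $L\bv$, and sum over the elements near $\supp\chi$.
\end{proof}

\subsection{Divergence correcting operators}

Tangential edge bubbles are classical for Taylor--Hood elements \cite{Boffi,DST,EM}. As in \cite{EM}, we only use them away from the boundary.

\begin{lemma}\label{lem:Pi}
If $r>m$, there exists a local projection $\Pi$ onto $\mathbb P^r(\cT)^d$ with the following property. For any compact subset of $\Omega$ and $N$ large, every $\by\in L^2(\Omega)^d$ supported in this subset satisfies $\Pi\by\in\bX_N$ and $Q_N\Pi\by=Q_N\by$.
\end{lemma}

\begin{proof}
Let $K$ be an element with $\overline K\subset\Omega$, and let $\mathcal P_K$ be the orthogonal projection on the elements of $\bX_N$ supported in $\omega_K$. Let $\varphi_i$ be the hat functions of the vertices of $K$, and $\bs\tau_{ij}$ unit vectors along its edges. For $q\in\mathbb P^m(\cT)$, set
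\[
\bw=\sum_{i<j}\varphi_i\varphi_j\,(\bs\tau_{ij}\cdot\nabla q)\,\bs\tau_{ij},\qquad\alpha^2=(\bw,\nabla q)=\sum_{i<j}\int_\Omega\varphi_i\varphi_j|\bs\tau_{ij}\cdot\nabla q|^2 .
\]
The function $\bs\tau_{ij}\cdot\nabla q$ is continuous across the faces which contain the edge $ij$, and $\varphi_i\varphi_j$ vanishes on all other faces. So $\bw\in\bX_N$, with support in $\omega_K$. We have $\|\bw\|\le C\alpha$ and, by scaling and regularity of the mesh, $\|\nabla q\|_K\le C\alpha$. Since $\alpha^2\le\|\bw\|\,\|\mathcal P_K\nabla q\|$, we get $\|\nabla q\|_K\le C\|\mathcal P_K\nabla q\|$.

The linear form $\mathcal P_K\nabla q\mapsto\int_K\by\cdot\nabla q$ is thus well defined, with norm at most $C\|\by\|_K$. Let $c_K\by$ be its Riesz representative in $\mathcal P_K\nabla\mathbb P^m(\cT)$, so that $(c_K\by,\nabla q)=\int_K\by\cdot\nabla q$. Then $\Pi=I^r+\sum_{\overline K\subset\Omega}c_K(I-I^r)$ has the required properties.
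\end{proof}

For $q\in\mathbb P^m(\cT)$, let $\rho q=(I-I^m)\sigma q$. This function has compact support in $D_1$, and $\rho1=0$. By Lemma \ref{lem:comm} and the Poincar\'e inequality on $D_1$,
\begin{equation}\label{eq:rho}
\|\nabla\rho q\|\le C\|q\|_{D_1},\qquad\|\rho q\|+h\|\nabla\rho q\|\le Ch^2\|\nabla q\|_{D_1}.
\end{equation}
Since $\nabla I^m\sigma q\in\nabla M_N$, we have for all $\bv\in\bX_N$
\begin{equation}\label{eq:SP}
(SP_N\bv,\nabla q)=(P_N\bv,\nabla\rho q)=-(\dive\bv,\rho q)-(Q_N\bv,\nabla\rho q).
\end{equation}

\begin{lemma}\label{lem:R}
If $r>m$, there exists a linear map $R:L^2(\Omega)^3\to\bX_N$, whose values are supported in $D_3$, such that $(R\by,\nabla q)=(\by,\nabla\rho q)$ for all $q\in\mathbb P^m(\cT)$ and
\[
\|R\by\|+h\|\nabla R\by\|\le Ch\|\by\|,\qquad\|R\by\|\le Ch^2\|\nabla\by\|\ \text{ if }\by\in H^1(\Omega)^3.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:rho}, the linear form $w\mapsto(\by,\nabla\rho I^mw)$ is represented by a function $\ell\in L^2$, supported in $D_2$ and with zero mean. It satisfies $\|\ell\|\le C\|\by\|$ and $\|\ell\|_{H^{-1}(\R^3)}\le C\min(h\|\by\|,h^2\|\nabla\by\|)$.

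The Bogovski\u\i\ operator $\mathcal B$ of the ball $D_2$ acts on distributions supported in $\overline{D_2}$ and preserves this support condition. It is bounded from $H^s(\R^3)$ to $H^{s+1}(\R^3)^3$ on such distributions for every real $s$, and $\dive\mathcal B\ell=\ell$ when $\ell$ has zero mean \cite{CM}. We set $R\by=-\Pi\mathcal B\ell$, and use the cases $s=-1,0$ together with the stability of $\Pi$.
\end{proof}

\subsection{Convergence to a suitable weak solution}

\begin{theorem}\label{thm:fe}
Let the spaces be given by \eqref{eq:fe} on regular meshes. Assume that $r>m$ or that $h_N^{r+1}=o(\dlt)$. Then \eqref{hyp:C} holds, and so does statement (iii) of Theorem \ref{thm:conv}.

For $d=3$, every limit of the scheme is moreover suitable if each point of $\Omega$ is the centre of a ball $D_3\Subset\Omega$ in which one of the following conditions holds:
\begin{enumerate}
\item[(a)] $h^2\le C\dlt$;
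\item[(b)] $r>m$ and $h^4=o(\dlt)$;
\item[(c)] $r>m$ and $h\le C\underline h$, with no condition on $\dlt$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\bphi\in C_c^\infty(\Omega)^d$ be divergence free, so that $Q_N\bphi=0$. If $r>m$, take $\bphi_N=\Pi\bphi$, for which $Q_N\bphi_N=0$. Otherwise take $\bphi_N=I^r\bphi$, for which $\|Q_N\bphi_N\|\le\|\bphi_N-\bphi\|\le Ch_N^{r+1}$. In both cases \eqref{hyp:C} follows from \eqref{eq:BH}. By Theorem \ref{thm:suit}, it remains to show that every $\chi\in C_c^\infty(D_1)$ is admissible.

\emph{Case (a).} Take $S_N=I^rS$ and $\fs_N(\bw,\bv)=(\bw,S\bv)$. Estimate \eqref{eq:comm} gives \eqref{L1}. With \eqref{eq:rho} and \eqref{eq:SP}, it also gives
\[
\|S_N\bv-S\bv\|+\|Q_NSP_N\bv\|\le Ch^2\|\nabla\bv\|+Ch\|Q_N\bv\|\le C\sqrt\dlt\,|\bv|_N,
\]
which implies \eqref{L2} and \eqref{L3}.

\emph{Case (b).} Let $A=\Pi S-R$ and $S_N^0=\Pi S-RP_N=A+RQ_N$. By \eqref{eq:comm} and Lemma \ref{lem:R}, both $A$ and $S_N^0$ satisfy \eqref{L1} with $\varepsilon_N=Ch$. By \eqref{eq:SP}, $Q_NS_N^0\bv=Q_NSQ_N\bv$, which gives \eqref{L2}. These facts only use $r>m$. Finally
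\[
\|S_N^0\bv-S\bv\|\le Ch^2\|\nabla\bv\|+Ch\|Q_N\bv\|\le C\big(h^2/\sqrt\dlt+h\big)|\bv|_N .
\]
So \eqref{hyp:L} holds with $S_N=S_N^0$ and $\fs_N(\bw,\bv)=(\bw,S\bv)$.

\emph{Case (c).} Here we have to make $S_N^0$ more nearly symmetric. Let $M'$ be the space of the elements of $\mathbb P^m(\cT)$ supported in $\overline{D_2}$, and let
\[
\bY=\{\bv\in\bX_N:\bv\perp\nabla M'\},\qquad\bZ=\{\bv\in\bX_N:Q_N\bv=0,\ \supp\bv\subset\overline{D_3}\}\subset\bY .
\]
Denote by $P_{\bY}$ and $P_{\bZ}$ the $L^2$-orthogonal projections. For $\bv\in\bX_N$, write $\bv_0=P_{\bY}\bv$ and $\bv_1=\bv-\bv_0$. If $\by$ is the orthogonal projection of $\bv$ on $\nabla M'$, then $\|\by\|\le\|Q_N\bv\|$ and $\bv-\Pi\by\in\bY$. Hence
\begin{equation}\label{eq:v1}
\|\bv_1\|\le\|\Pi\by\|\le C\|Q_N\bv\| .
\end{equation}
We have $(A\bv,\nabla q)=(\bv,\nabla I^m\sigma q)$ and $I^m\sigma q\in M'$, so $A$ maps $\bY$ into $\bZ$. Let $A'=P_{\bZ}SP_{\bZ}$. For $\bv\in\bY$ and $\bw\in\bZ$, the fact that $A\bw\in\bZ$ gives
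\[
(A'\bv-A\bv,\bw)=(P_{\bZ}\bv-\bv,S\bw-A\bw)+(S\bv-A\bv,\bw)\le Ch\|\bv\|\,\|\bw\| .
\]
Thus $\|(A'-A)\bv\|\le Ch\|\bv\|$ on $\bY$. We define
\[
S_N\bv=S_N^0\bv+(A'-A)\bv_0=A'\bv+A\bv_1+RQ_N\bv .
\]
The correction $(A'-A)\bv_0$ lies in $\bZ$, so \eqref{L2} is unaffected. The inverse inequality in $D_3$ bounds its gradient by $C(h/\underline h)\|\bv\|$, so \eqref{L1} still holds. Finally, let
\[
\fs_N(\bw,\bv)=(\bw,A'\bv)+(\bw_1,S\bv_1),
\]
which is symmetric. Since $A\bw_0\in\bY$ is orthogonal to $\bv_1$,
\[
(\bw,S_N\bv)-\fs_N(\bw,\bv)=(\bw,(A-S)\bv_1)+((S-A)\bw_0,\bv_1)+(\bw,RQ_N\bv).
\]
By \eqref{eq:v1}, this is bounded by $Ch\|\bw\|\,\|Q_N\bv\|$, which proves \eqref{L3}.
\end{proof}

\begin{remark}
Conditions (a)--(c) only concern the interior of $\Omega$. The theorem therefore covers meshes which are arbitrarily graded towards the boundary, including those on which the inf-sup condition is shown to fail in \cite{EM}. The idea of replacing the interpolator of \cite{EM} by a relation between the mesh size and the time step appears in \cite{Weber1}.
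\end{remark}

\section{Fourier approximation on the torus}\label{sec:fourier}

We now replace $\Omega$ by $\mathbb T^3=(\R/2\pi\mathbb Z)^3$, with velocities and data of zero mean. Let $\Lambda=\Lambda_N\to\infty$, with no relation to $\dlt$. The spaces $\bX_N$ and $M_N$ consist of the real trigonometric polynomials with frequencies $0<|\xi|\le\Lambda$, where $|\xi|$ is the Euclidean norm. We denote by $E_N$ the corresponding truncation. Assumptions \eqref{hyp:M} and \eqref{hyp:C} hold, with $\bphi_N=E_N\bphi$.

Sections \ref{sec:scheme} and \ref{sec:conv} and Lemmas \ref{lem:S}--\ref{lem:crit} hold with the same proofs, the Laplace operator being now periodic. In Lemma \ref{lem:defect} we get $\eta=0$ and a pressure in $L^{3/2}(L^{3/2})$. We may take for $\chi$ a real trigonometric polynomial. Then $S$ shifts frequencies by at most some $\mu\ge1$, which we fix. We denote by $\bv^\sharp$ the part of $\bv$ with frequencies $\Lambda-\mu<|\xi|\le\Lambda$.

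The natural choice $S_N=E_NS$ does not satisfy \eqref{L1}. The error that it produces only involves the last shell $\tu_N^\sharp$ (compare the conditional results of \cite{BCI}). We show that the dissipation in this shell tends to $0$.

\subsection{An estimate on spherical shells}

Let $\mathsf p_1(\xi)=I-\xi\otimes\xi/|\xi|^2$ and $\mathsf p_2(\xi)=\xi\otimes\xi/|\xi|^2$.

\begin{lemma}\label{lem:shell}
Let $\mathsf p\in\{\mathsf p_1,\mathsf p_2\}$. For $\Lambda$ large and all $\bW\in L^1(\mathbb T^3)^3$,
\[
\sum_{\Lambda-\mu<|\xi|\le\Lambda}|\mathsf p\widehat\bW(\xi)|^2\le C\Lambda^{-1/2}\sum_{\Lambda/2\le|\xi|\le\Lambda}|\mathsf p\widehat\bW(\xi)|^2+C\Lambda^{3/2}\|\bW\|_{L^1}^2,
\]
where $C$ depends only on $\mu$.
\end{lemma}

\begin{proof}
Let $\beta\in C_c^\infty(-2\mu,2\mu)$, with $0\le\beta\le1$ and $\beta=1$ on $[-\mu,\mu]$. For $\lambda\ge4\mu$, set
\[
\Theta(\lambda)=\sum_{\xi}\beta(|\xi|-\lambda)\,|\mathsf p\widehat\bW(\xi)|^2 .
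\]
Counting lattice points gives $\Theta(\lambda)\le C\lambda^2\|\bW\|_{L^1}^2$. We claim that the derivative is smaller by one power:
\begin{equation}\label{eq:theta}
|\Theta'(\lambda)|\le C\lambda\|\bW\|_{L^1}^2 .
\end{equation}
Since $\mathsf p(\xi)$ is an orthogonal projection, it suffices to bound the kernel $\sum_\xi\beta'(|\xi|-\lambda)\mathsf p(\xi)e^{i\xi\cdot x}$ by $C\lambda$. By Poisson's formula, this kernel equals $\sum_{j\in\mathbb Z^3}\mathsf k(x+2\pi j)$, where
\[
\mathsf k(x)=\int_0^\infty\beta'(\varrho-\lambda)\,\varrho^2\,\mathsf M(\varrho x)\,\mathrm d\varrho,\qquad\mathsf M(y)=\int_{\mathbb S^2}\mathsf p(\theta)e^{i\theta\cdot y}\,\mathrm d\theta .
\]
The entries of $\mathsf M$ are linear combinations of $\sin|y|/|y|$ and of its second derivatives. So $\mathsf M$ is smooth, and it is a finite sum of terms $c(y/|y|)|y|^{-l}e^{\pm i|y|}$, with $l\in\{1,2,3\}$ and $c$ smooth. In particular $|\mathsf M(y)|+|y||\nabla\mathsf M(y)|\le C$, and therefore $|\partial_\varrho(\varrho^2\mathsf M(\varrho x))|\le C\varrho$. Moving the derivative off $\beta$ gives $|\mathsf k(x)|\le C\lambda$ for all $x$. For $|x|\ge1$, three integrations by parts against $e^{\pm i\varrho|x|}$ give $|\mathsf k(x)|\le C\lambda|x|^{-4}$. Summing over $j$ proves \eqref{eq:theta}.

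The left-hand side in the lemma is at most $\Theta(\Lambda)$. For $\lambda\in[\Lambda-2\mu-\sqrt\Lambda,\Lambda-2\mu]$, \eqref{eq:theta} gives $\Theta(\Lambda)\le\Theta(\lambda)+C\Lambda^{3/2}\|\bW\|_{L^1}^2$, and $\Theta(\lambda)$ only involves frequencies $\Lambda/2\le|\xi|\le\Lambda$. We conclude by averaging over these $\lambda$, since $\int\beta\le4\mu$.
\end{proof}

\subsection{Dissipation in the last shell}

\begin{lemma}\label{lem:last}
Under Assumption \eqref{hyp:data}, we have $\Lambda\|\tu_N^\sharp\|_{L^2(L^2)}\to0$.
\end{lemma}

\begin{proof}
Let $\bB^n=\bB(\tu^n,\tu^{n+1})$ for $n<N$. By \eqref{eq:est},
\begin{equation}\label{eq:BL1}
\dlt\sum_n\|\bB^n\|_{L^1}^2\le C .
\end{equation}
We regard $-\bB^n$ as a source term in the linear scheme obtained by deleting $b$ from \eqref{eq:pred}, and we continue this linear scheme for $n\ge N$ with no source. It acts on each frequency separately. Write $\tu^n=\bv^n+\bw^n$, where $\bv^n$ is generated by $\bu_0$ and $\bff$, and $\bw^n$ by $-\bB^n$ with zero initial datum. The identity \eqref{eq:energy}, applied to $\tu^n$, to $\bv^n$ and to $(\bv^n)^\sharp$, gives
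\begin{equation}\label{eq:split}
\dlt\sum_{n\ge1}\|\nabla\bw^n\|^2\le C,\qquad\dlt\sum_{n\ge1}\|\nabla(\bv^n)^\sharp\|^2\le C\big(\|\bu_0^\sharp\|^2+\|\bff^\sharp\|_{L^2(H^{-1})}^2\big)\to0 .
\end{equation}
For $|\zeta|<1$, let $\gamma_1=(1-\zeta)/\dlt$ and $\gamma_2=1/(\dlt(1-\zeta))$. Both have positive real part. Multiplying the linear scheme by $\zeta^n$ and summing, we find for $0<|\xi|\le\Lambda$ and $i=1,2$
\[
(|\xi|^2+\gamma_i)\sum_{n\ge0}\mathsf p_i\widehat{\bw^{n+1}}(\xi)\,\zeta^n=-\sum_{n\ge0}\mathsf p_i\widehat{\bB^n}(\xi)\,\zeta^n .
\]
We freeze $|\xi|$ at $\Lambda$, and define $\bW_i^n\in L^1(\mathbb T^3)^3$ by $(\Lambda^2+\gamma_i)\sum_n\bW_i^n\zeta^n=-\sum_n\bB^n\zeta^n$. With $\kappa=\dlt\,\Lambda^2$, we have
\[
\frac{\Lambda^2}{\Lambda^2+\gamma_1}=\frac{\kappa}{1+\kappa-\zeta},\qquad\frac{\Lambda^2}{\Lambda^2+\gamma_2}=1-\frac1{1+\kappa-\kappa\zeta}.
\]
The Taylor coefficients of each of these functions have $\ell^1$ norm at most $2$. Young's inequality and \eqref{eq:BL1} give $\dlt\sum_n\|\bW_i^n\|_{L^1}^2\le C\Lambda^{-4}$.

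For $\Lambda/2\le|\xi|\le\Lambda$, the modulus of $(\Lambda^2+\gamma_i)/(|\xi|^2+\gamma_i)$ lies between $1$ and $4$. By Parseval's identity in $\zeta$, the sums $\sum_n|\mathsf p_i\widehat{\bw^{n+1}}(\xi)|^2$ and $\sum_n|\mathsf p_i\widehat{\bW_i^n}(\xi)|^2$ are then within a factor $16$ of each other. Applying Lemma \ref{lem:shell} to each $\bW_i^n$ and summing over $n$ and $i$, we obtain
\[
\Lambda^2\dlt\sum_n\|(\bw^n)^\sharp\|^2\le C\Lambda^{-1/2}\dlt\sum_n\|\nabla\bw^n\|^2+C\Lambda^{7/2}\Lambda^{-4}\le C\Lambda^{-1/2}.
\]
Together with \eqref{eq:split}, this proves the lemma.
\end{proof}

\subsection{Convergence to a suitable weak solution}

We also consider the classical Fourier--Galerkin approximation. This is the function $\bu_N^G:[0,T]\to\bX_N\cap\bV$ such that $\bu_N^G(0)=E_NP_{\bV}\bu_0$ and
\[
(\partial_t\bu_N^G,\bw)+b(\bu_N^G,\bu_N^G,\bw)+a(\bu_N^G,\bw)=\langle\bff,\bw\rangle\quad\text{for all }\bw\in\bX_N\cap\bV .
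\]

\begin{theorem}\label{thm:fourier}
On $\mathbb T^3$, under Assumption \eqref{hyp:data} and for any sequence $\Lambda_N\to\infty$, every limit of the projection scheme is a suitable weak solution. So is every weak cluster point of $(\bu_N^G)$ in $L^2(L^2)$.
\end{theorem}

\begin{proof}
The normalized squares of the Dirichlet kernels form an approximate identity. So it suffices to check \eqref{eq:crit} when $\chi$ is a real trigonometric polynomial. We take $S_N=E_NS$.

For $n\ge1$, the fields $\bz^n$ and $\bg^n$ belong to $\bX_N$, and $\bu^n$ is exactly divergence free. Hence $(\bg^n,S\bu^n)=0$ and, by \eqref{eq:z},
\[
(\bz^{n+1}-\bz^n+\bg^n,S_N\tu^{n+1})=(\bz^{n+1}-\bz^n,S\bz^{n+1})\ge\frac12(S\bz^{n+1},\bz^{n+1})-\frac12(S\bz^n,\bz^n).
\]
As $\bz_N\to\bu$ in $L^2(L^2)$, summation by parts gives the first part of \eqref{eq:crit}.

Next, $\br_N=-(I-E_N)S\tu_N^\sharp$ has its frequencies in the set $\Lambda<|\xi|\le\Lambda+\mu$, which contains at most $C\Lambda^2$ lattice points. Hence $\|\br_N\|_{L^\infty}+\|\nabla\br_N\|\le C\Lambda\|\tu_N^\sharp\|$. By \eqref{eq:est}, \eqref{eq:BL1} and Lemma \ref{lem:last},
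\[
\int_0^T|\cL_N(\br_N)|\dt\le C\Lambda\|\tu_N^\sharp\|_{L^2(L^2)}\to0 .
\]
This proves the first assertion.

The sequence $\bu_N^G$ is classically bounded in $L^\infty(L^2)\cap L^2(H^1)$ and relatively compact in $L^2(L^2)$, and its cluster points are weak solutions. We replace $\tu_N$ and $\tu_N^-$ by $\bu_N^G$ and use the divergence-free test function $\psi E_NS\bu_N^G$. The time derivative gives exactly $-\frac12\int\psi'(S\bu_N^G,\bu_N^G)$. The proof of Lemma \ref{lem:crit} and the above bound on $\cL_N(\br_N)$ are unchanged. In the proof of Lemma \ref{lem:last} only $\mathsf p_1$ occurs. We extend $\bB=\bB(\bu_N^G,\bu_N^G)$ and $\bff$ by zero after $T$, and take
\[
\bW(t)=-\int_0^te^{-\Lambda^2(t-s)}\bB(s)\,\mathrm ds,\qquad\int_0^\infty\|\bW\|_{L^1}^2\dt\le C\Lambda^{-4}.
\]
Parseval's identity is replaced by Plancherel's theorem in time, with $\gamma_1=i\tau$, $\tau\in\R$. The same computation gives $\Lambda\|(\bu_N^G)^\sharp\|_{L^2(L^2)}\to0$, which concludes the proof.
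\end{proof}

\section{Is every limit of a convergent scheme suitable?}\label{sec:open}

Condition \eqref{hyp:C} characterizes convergence, but we do not know whether it implies suitability on its own. This question includes that of Hopf's method with an arbitrary basis, and we have not treated the Stokes eigenfunctions of a bounded domain. For Taylor--Hood elements, Theorem \ref{thm:fe} only leaves out the case where the meshes are not locally quasi-uniform and, at the same time, the time step is of order $h^4$ or smaller. On the torus, \eqref{eq:theta} uses the curvature of the sphere, and our proof does not cover truncation to a cube. Finally, \eqref{eq:lei} is an interior inequality, as in \cite{CKN}; we make no claim at the boundary.

\appendix
\section{Integrability of the pressure}

\begin{remark}\label{rem:pressure}
Let $d=3$ and $\bff\in L^2(L^2)$. Then every weak solution has a locally integrable pressure. Indeed, there exists $q\in(6/5,3/2)$, depending on the Lipschitz domain $\Omega$, such that the Helmholtz projection is bounded on $L^q$ and the Stokes operator has maximal $L^s(L^q)$ regularity for $1<s<\infty$ \cite{KW,Tolk}. Define $s>1$ by $2/s+3/q=4$, so that $\bff-(\bu\cdot\nabla)\bu\in L^s(L^q)$. By Duhamel's formula, $\bu$ is the sum of the Stokes evolution of $\bu(0)$, which is smooth in $t>0$ with values in $\bV$, and of a function whose time derivative lies in $L^s(L^q)\subset L^s(H^{-1})$. Hence $\bff-\partial_t\bu-(\bu\cdot\nabla)\bu+\Delta\bu$ belongs to $L^s_{\rm loc}((0,T];H^{-1})$ and vanishes on $\bV^1$. It is therefore the gradient of some $p\in L^s_{\rm loc}((0,T];L^2(\Omega))$.
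\end{remark}

\end{document}
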